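# Ample strongly minimal sets without groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a strongly minimal set that is $n$-ample for every $n$ and interprets no infinite group. The same construction shows that the ample hierarchy is strict among strongly minimal sets, and that a strongly minimal theory need not be equational. It combines hyperfree orderings, as used for free Steiner triple systems, with a new predimension obtained from Gram determinants over $\mathbb Z[t]/(t^{n+1})$. We also show that the theory of free Steiner triple systems is not equational.

## 1. Introduction

Barbina and Casanovas [BC] use hyperfree orderings (HF-orderings) to axiomatise free Steiner triple systems and prove them stable. Parallel results hold for other free geometries [HP, AT, PQ]. None of these theories has finite rank. Hrushovski's predimension method [H] does give geometries of finite rank, including strongly minimal Steiner systems [BaP]. A question behind both lines of work is how complicated forking can be when no group or field is present.

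The standard measure is the ample hierarchy of Pillay [P] and Evans [E]. A stable theory is **$n$-ample** if, after naming parameters, there are tuples $a_0,\dots,a_n$ such that

- **(A1)** $\operatorname{acl}^{eq}(a_0\dots a_{i-1}a_i)\cap\operatorname{acl}^{eq}(a_0\dots a_{i-1}a_{i+1})=\operatorname{acl}^{eq}(a_0\dots a_{i-1})$ for $0\le i<n$;
- **(A2)** $a_{i+1}$ is independent from $a_0\dots a_{i-1}$ over $a_i$ for $1\le i<n$;
- **(A3)** $a_n$ is not independent from $a_0$.

An infinite field makes a stable theory $n$-ample for all $n$ [P]. Zilber's conjecture predicted that a 1-ample strongly minimal set interprets an infinite field, and Hrushovski refuted this [H]. The remaining question, stated for example in [T], is whether a strongly minimal set that is $n$-ample for *all* $n$ must interpret an infinite field.

**Previous results.** In infinite rank, Baudisch and Pillay [BP] found a 2-ample theory with no infinite group, and Evans [E] found one that is $n$-ample for all $n$. Tent [T] and Baudisch, Martin-Pizarro and Ziegler [BMZ] proved the hierarchy strict for $\omega$-stable theories of infinite rank. In finite rank, the best result known to us is that of Müller and Tent [MT]: there are almost strongly minimal geometries that are 2-ample but not 3-ample.

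A second question concerns Srour's equations. A formula $\varphi(x;y)$ is an **equation** if there is no sequence $(a_i,b_i)_{i<\omega}$ with $\varphi(a_i,b_j)$ for all $i<j$ and $\neg\varphi(a_i,b_i)$ for all $i$. A theory is **equational** if every formula is a Boolean combination of equations. It is **1-equational** if this holds whenever $x$ is a single variable. The known stable non-equational theories are coloured pseudospaces [HS, MZ] and free groups and their relatives [S, MS]. None has finite rank. Whether 1-equationality implies equationality is recorded as open in [MS, MZ].

**Theorem A.** *For each $m\in\{1,2,\dots\}\cup\{\infty\}$ there is a strongly minimal theory $T_m$ in a countable language such that:*

1. *$T_m$ interprets no infinite group;*
2. *$T_m$ is $n$-ample if and only if $n\le m$;*
3. *if $m\ge2$, then $T_m$ is 1-equational but not equational.*

So both questions have negative answers. The mechanism behind (3) already occurs in the theory studied in [BC].

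**Theorem B.** *The theory of infinite free Steiner triple systems is not equational.*

**The idea.** Up to normalisation, the entropy of a Gaussian vector is the logarithm of a Gram determinant. It is submodular, and additive on orthogonal amalgams. A Gaussian Markov chain with covariances $t^{|i-j|}$ has the pattern (A1)–(A3). We make this entropy discrete by treating $t$ as nilpotent and keeping suitable Taylor coefficients. Submodularity survives on "convex" subsets of structures with an HF-ordering (Sections 2 and 3). We then collapse to finite rank, following the scheme of [H].

We use Fraïssé–Hrushovski limits and basic stability theory as in [TZ]. We also use the Lascar–Pillay theorem [TZ, §8.4] in this form: in a strongly minimal theory, over an infinite parameter set, every imaginary is interalgebraic with a real tuple.

We write $XY$ for $X\cup Y$. For a function $f$ on finite sets, $f(X/Y)=f(XY)-f(Y)$.

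## 2. Truncated Gram structures

Fix $n\ge1$ and let $\Lambda=\mathbb Z[t]/(t^{n+1})$. A **Gram structure of order $n$** is a set $M$ with a symmetric function $\langle\,,\rangle:M^2\to\Lambda$ such that $\langle x,x\rangle=1$ and $\langle x,y\rangle\in t\Lambda$ for $x\ne y$.

Let $V_X$ be the free $\Lambda$-module on $X\subseteq M$, and extend the form bilinearly. For $v\in V_M$, write $v(x)$ for its coordinate at $x$ and $v|_X$ for its part supported on $X$. Write $v=\sum_{k\le n}v_kt^k$ with integer vectors $v_k$, and likewise for scalars.

The Gram matrix of a finite set $Y$ is the identity modulo $t$, so it is invertible. Hence there is an orthogonal projection $\pi_Y:V_M\to V_Y$. Modulo $t$ it is $v\mapsto v|_Y$. If $A\subseteq Y$, then $\pi_A\pi_Y=\pi_Y\pi_A=\pi_A$.

For $1\le k\le n$, let $\langle x,y\rangle^{(k)}\in\mathbb Z[t]$ be the polynomial of degree at most $k$ congruent to $\langle x,y\rangle$ modulo $t^{k+1}$. Extend this form $\mathbb Z[t]$-bilinearly, without further truncation. For finite $X$ put
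$$\beta_k(X)=[t^{2k}]\,\log\det\big(\langle x,y\rangle^{(k)}\big)_{x,y\in X}.$$
The derivative of this logarithm has integer coefficients, so $2k\,\beta_k(X)\in\mathbb Z$.

**Lemma 2.1.** *Let $z\notin Y$, $u=\pi_Yz$, and $v=\sum_{j<k}u_jt^j$, viewed over $\mathbb Z[t]$. Then*
$$\beta_k(z/Y)=-|u_k|_2^2+[t^{2k}]\log\langle z-v,z-v\rangle^{(k)}.$$
*In particular, $\beta_k(z/Y)$ depends on $Y$ only through $\pi_Yz$.*

*Proof.* Let $G$ be the matrix of $\langle\,,\rangle^{(k)}$ on $Y$, and let $s=(\langle y,z\rangle^{(k)})_{y\in Y}$. Adding $z$ multiplies the determinant by
$$1-s^TG^{-1}s=\langle z-v,z-v\rangle^{(k)}-(s-Gv)^TG^{-1}(s-Gv).$$
Modulo $t^{k+1}$ we have $s\equiv Gu$, so $s-Gv\equiv t^ku_k$. The subtracted term is therefore $|u_k|_2^2t^{2k}$ modulo $t^{2k+1}$. The first term on the right is $1$ modulo $t$. Now take logarithms. ∎

### The constants

Put $L=4^{n+1}+1$, $c=1/(8(2L+5))$ and $\theta_0=1$. For $k=1,\dots,n$ in turn, choose a positive integer
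$$\rho_k\ge\sum_{0<j<k}\rho_{k-j}/\theta_j,$$
and then a sufficiently small rational $\theta_k$ with $0<\theta_k<\theta_{k-1}$. Define
$$\|v\|=\sum_{k=0}^n\theta_k|v_k|_1,\qquad \beta=\sum_{k=1}^n\theta_k\beta_k,$$
with the same norm on scalars. "Sufficiently small" means that the following hold.

- **(C1)** $\theta_{i+j}\le\theta_i\theta_j$ whenever $i+j\le n$.
- **(C2)** $\sum_{k\ge1}\theta_k\rho_k\le1/(2L)$.
- **(C3)** $\sum_{k>j}\theta_k\eta_k\le\theta_j/2$ for $j\ge1$. Here $\eta_k$ is the constant in the proof of Lemma 2.3. It depends only on $n,\rho_1,\dots,\rho_k,\theta_1,\dots,\theta_{k-1}$.
- **(C4)** In each of the finitely many Gram structures with at most $n+1$ elements and all coefficients in $\{0,1\}$, we have $\|\pi_Yz\|\le1$ and $\beta(z/Y)>-c$ whenever $z\notin Y$.

All four follow from upper bounds on each $\theta_k$ in terms of earlier choices, so the constants exist.

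From now on Gram structures are required to be **bounded**: $|\langle x,y\rangle_k|\le\rho_k$ for $1\le k\le n$. Thus $\|\langle x,y\rangle\|\le1/(2L)$ for $x\neq y$. By (C1), $\|\lambda v\|\le\|\lambda\|\|v\|$. So the operator norm of a $\Lambda$-linear map is the supremum of its norms on basis vectors.

### Convexity

A finite set $Y\subseteq M$ is **convex** in $M$ if $\|\pi_Y\|\le1$. The empty set and singletons are convex. A convex subset of a convex set is convex, since projections compose.

**Lemma 2.2.** *If $X,Y$ are convex, then $X\cap Y$ is convex and $\|\pi_{XY}\|\le L$.*

*Proof.* We use a nilpotent form of von Neumann's alternating projections. Let $A=X\cap Y$ and $R=\pi_X\pi_Y-\pi_A$. Then $R\equiv0$ modulo $t$, and $R\pi_A=\pi_AR=0$. So $\pi_A=(\pi_X\pi_Y)^{n+1}$ has norm at most 1.

The map $(1-\pi_X)(1-\pi_Y)$ fixes $V_{XY}^\perp$ pointwise and sends $V_{XY}$ into $tV_{XY}$. Its $(n+1)$st power is therefore $1-\pi_{XY}$, which consequently has norm at most $4^{n+1}$. ∎

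**Lemma 2.3.** *Let $S'\subseteq S$ be finite, with $\|\pi_S\|,\|\pi_{S'}\|\le L$. Let $z\notin S$ and $w=(\pi_Sz)|_{S\setminus S'}$. Then*
$$\beta(z/S)\le\beta(z/S')-\|w\|/2.$$

*Proof.* Write $O_k(1)$ for a quantity bounded in terms of $n,\rho_1,\dots,\rho_k,\theta_1,\dots,\theta_{k-1}$. Put $u=\pi_Sz$, $u'=\pi_{S'}z$ and $p=\pi_{S'}w$. Then $u'=u|_{S'}+p$. The vectors $u,u',w$ have zero constant term, and their $i$th coefficients have $\ell^1$-norm at most $L/\theta_i$.

Each $\pi_{S'}w_i$ has zero constant term. Hence $p_k=\sum_{0<i<k}(\pi_{S'}w_i)_{k-i}$, and
$$|p_k|_1\le\sum_{0<i<k}L^2/(\theta_i\theta_{k-i})=O_k(1).$$
For $y\in S'$, comparing coefficients in $\langle u',y\rangle=\langle z,y\rangle$ gives
$$u'_k(y)=\langle z,y\rangle_k-\sum_{0<i<k}\langle u'_i,y\rangle_{k-i}.$$
So $|u'_k|_\infty=O_k(1)$. It follows that
$$|u_k|_2^2=|w_k|_2^2+|u'_k-p_k|_2^2=|w_k|_2^2+|u'_k|_2^2+O_k(1).$$
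For both $S$ and $S'$, the logarithmic term in Lemma 2.1 is $O_k(1)$. Thus there is a constant $\eta_k\ge0$, with the dependence stated in (C3), such that
$$\beta_k(z/S)-\beta_k(z/S')\le-|w_k|_2^2+\eta_k.$$

If $w_i=0$ for all $i<k$, then $p_i=0$ for all $i\le k$ and the two logarithmic terms coincide. In that case the difference is exactly $-|w_k|_2^2$. This settles the case $w=0$.

Otherwise let $j$ be least with $w_j\ne0$. Integer vectors satisfy $|w_k|_2^2\ge|w_k|_1$, and $\|w\|\ge\theta_j$. By (C3),
$$\beta(z/S)-\beta(z/S')\le-\|w\|+\sum_{k>j}\theta_k\eta_k\le-\|w\|/2.\qquad∎$$

An **HF-ordering** of a finite Gram structure is a linear ordering whose initial segments are convex. As in [BC], it limits how strongly an element is attached to its predecessors. By Lemma 2.2 it restricts to an HF-ordering of any convex subset.

The next proposition is the main estimate.

**Proposition 2.4.** *Let $Z$ have an HF-ordering. Let $X,Y$ be convex in $Z$ and put $A=X\cap Y$. Let $H\subseteq Z\setminus XY$ be such that $Z\setminus\{h\}$ is not convex for any $h\in H$. Then*
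$$\beta(Z/Y)\le\beta(X/A)-2c|H|.$$
*If $\beta(Z/Y)=\beta(X/A)$, then $\pi_Yx=\pi_Ax$ for all $x\in X$.*

*Proof.* For $z\in Z\setminus Y$, put $S_z=Y\cup\{z':z'<z\}$. Put $S'_z=S_z\cap X$ if $z\in X$, and $S'_z=\emptyset$ otherwise. Each of these sets is a union of two convex sets, so its projection has norm at most $L$. Let
$$u_z=\pi_{S_z}z,\qquad w_z=u_z|_{S_z\setminus S'_z},\qquad \sigma=\sum_z\|w_z\|.$$
Summing Lemma 2.3 over $z$ gives
$$\beta(Z/Y)\le\beta(X/A)-\sigma/2.\tag{1}$$
If $\sigma=0$, then $u_z\in V_{S'_z}$ for $z\in X\setminus A$. Induction along the ordering then gives $\pi_Yz=\pi_Yu_z\in V_A$. This proves the last assertion.

It remains to bound $\sigma$ from below. The vectors $\xi_z=z-u_z$ are pairwise orthogonal and orthogonal to $Y$. Together with $Y$ they form a basis of $V_Z$. Put $q_z=\langle\xi_z,\xi_z\rangle=1-\langle u_z,z\rangle$. By (C2), $\|1-q_z\|\le\|u_z\|/(2L)\le1/2$. Hence $\|q_z^{-1}\|\le2$ and $\|q_z^{-1}-1\|\le\|u_z\|$.

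For $h\in H$ define
$$h^*=\sum_zq_z^{-1}\xi_z(h)\,\xi_z.$$
Checking on the basis above shows that $\langle h^*,v\rangle=v(h)$ for all $v\in V_Z$. Separating the term $z=h$ gives
$$\|h^*-h\|\le3\|u_h\|+2(L+1)\sum_z\|u_z(h)\|.$$
Since $h\notin X$, we have $u_h=w_h$ and $u_z(h)=w_z(h)$. Therefore $\sum_{h\in H}\|h^*-h\|\le(2L+5)\sigma$.

Suppose $\|h^*-h\|\le1/2$, and write $h^*=(1+\lambda)h+g$ with $g(h)=0$. As $h^*$ is orthogonal to $Z\setminus\{h\}$, we get $\pi_{Z\setminus\{h\}}h=-(1+\lambda)^{-1}g$. This has norm at most 1, so $Z\setminus\{h\}$ is convex, contrary to assumption.

Hence $|H|/2\le(2L+5)\sigma$, that is, $\sigma/2\ge2c|H|$. Now apply (1). ∎

Finally, put
$$\delta_n(X)=N\big(c|X|+\beta(X)\big),$$
where the positive integer $N$ makes $Nc$ and all $N\theta_k/(2k)$ integers. Then $\delta_n$ is integer valued.

## 3. The predimension

Fix $m$. A **structure** $M$ now consists of:

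- a set $M_0$;
- a bounded Gram structure $M_n$ of order $n$, for each integer $n$ with $1\le n\le m$;
- a bipartite graph between $M_0$ and the union of the other sorts.

Each sort uses its own constants from Section 2. The language has the edge relations and one binary relation for each permitted value of each form. So any finite set of sorts carries only finitely many relations.

Projections and orthogonality are taken within each sort $M_n$, $n\ge1$. A finite set is convex if it is convex in each of these sorts. Convexity of a given tuple is first-order. HF-orderings are defined as before. With $e$ counting edges, put
$$\delta(X)=|X\cap M_0|+\sum_{n\ge1}\delta_n(X\cap M_n)-e(X).$$

For $x\notin Y$, let $\operatorname{supp}(x/Y)$ consist of the neighbours of $x$ in $Y$ and, if $x\notin M_0$, the support of $\pi_Yx$. For a set $P$ disjoint from $Y$, let $\operatorname{supp}(P/Y)$ be the union of these sets over $x\in P$.

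Let $A=X\cap Y$. We call $XY$ **free over $A$**, and write $XY=X\otimes_AY$, if there are no edges between $X\setminus A$ and $Y\setminus A$, and
$$\langle x,y\rangle=\langle\pi_Ax,\pi_Ay\rangle$$
for all $x\in X$ and $y\in Y$ in the same Gram sort. This condition is symmetric in $X$ and $Y$. For finite $Y$ it says that $\operatorname{supp}(X\setminus A/Y)\subseteq A$.

**Lemma 3.1.**

(a) *If structures $X,Y$ intersect in a common substructure $A$ that is convex in $X$, then these rules define a structure $X\otimes_AY$.*

(b) *Suppose $XY=X\otimes_AY$, with $Y$ and $P\subseteq X\setminus A$ finite. Then $\delta(P/Y)=\delta(P/A)$. Moreover, $YP$ is convex in $XY$ if and only if $AP$ is convex in $X$.*

*Proof.* (a) Only boundedness needs checking. For $x\in X\setminus A$ and $y\in Y\setminus A$, the $k$th coefficient of $\langle\pi_Ax,y\rangle$ has absolute value at most $\sum_{0<j<k}\rho_{k-j}/\theta_j\le\rho_k$.

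(b) A vector in $V_X$ orthogonal to $A$ is orthogonal to $Y$. So $\pi_{YP}x=\pi_{AP}x$ for $x\in X$, which gives the statement on convexity. For the statement on $\delta$, add the elements of $P$ one at a time and use Lemma 2.1. ∎

Write $\operatorname{hull}(F)$ for the least convex set containing $F$. By Lemma 2.2 it exists whenever some convex set contains $F$. It has no new elements of sort $0$.

**Lemma 3.2.** *Let $X,Y$ be convex in a finite structure with an HF-ordering. Put $A=X\cap Y$ and $Z=\operatorname{hull}(XY)$. Then*
$$\delta(Z/Y)\le\delta(X/A)-|Z\setminus XY|-e(X\setminus A,\,Y\setminus A).$$
*If $\delta(Z/Y)=\delta(X/A)$, then $Z=X\otimes_AY$.*

*Proof.* In each Gram sort apply Proposition 2.4 with $H=Z\setminus XY$, which is allowed by minimality of $Z$. It gives $\delta_n(Z/Y)\le\delta_n(X/A)-Nc|H|$, and $Nc\ge1$. Add these inequalities and count edges. The equality case follows from that of Proposition 2.4. ∎

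A set $A$ is **strong** in $M$, written $A\le M$, if it is convex and $\delta(X)\ge\delta(A)$ for every convex $X\supseteq A$. In a structure with an HF-ordering, Lemma 3.2 has the usual consequences.

- **(S1)** If $Y\le M$ and $X$ is convex, then $X\cap Y\le X$. Hence $\le$ is transitive, and intersections of strong sets are strong.
- **(S2)** If $Y\le M$, $X$ is convex and $\delta(X/X\cap Y)\le0$, then equality holds, $XY$ is free over $X\cap Y$, and $XY\le M$.

Both follow from $\delta(X'/X'\cap Y)\ge\delta(\operatorname{hull}(X'Y)/Y)\ge0$, which holds for every convex $X'$.

Let $\mathcal K$ be the class of finite structures $M$ that have an HF-ordering and satisfy $\emptyset\le M$. It is closed under convex subsets.

**Lemma 3.3.**

(a) *In a member of $\mathcal K$, we have $|\operatorname{hull}(F)\setminus F|\le\sum_{x\in F}\delta(x)$.*

(b) *If $A\le B\in\mathcal K$ and $A\subseteq M\in\mathcal K$, then $M\le M\otimes_AB\in\mathcal K$. If also $A\le M$, then $B\le M\otimes_AB$.*

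*Proof.* (a) Apply Proposition 2.4 in each Gram sort of $Z=\operatorname{hull}(F)$, with $X=Y=\emptyset$ and $H=Z\setminus F$. It gives $0\le\delta(Z)\le\sum_{x\in F}\delta(x)-|Z\setminus F|$.

(b) Starting from $B$, remove elements of $B\setminus A$ one at a time for as long as the remaining set can be kept convex. Elements of sort $0$ can always be removed. If we stopped at $Z\ne A$, Proposition 2.4 with $X=Y=A$ and $H=Z\setminus A$ would give $\delta(Z/A)<0$.

So a chain of convex sets leads from $A$ to $B$ in one-element steps. By Lemma 3.1, this chain extends an HF-ordering of $M$ to one of $M\otimes_AB$. The same lemma gives both claims of strongness. Transitivity then gives $\emptyset\le M\otimes_AB$. ∎

Let $\overline{\mathcal K}$ be the class of structures in which every finite set lies in a convex set and every convex set belongs to $\mathcal K$. By Lemma 3.3(a), this class is elementary. Lemma 3.2, (S1) and (S2) hold in its members.

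In a member of $\overline{\mathcal K}$, each finite $F$ has a least strong superset $\operatorname{cl}(F)$. Put
$$d(F)=\delta(\operatorname{cl}F)=\min\{\delta(X):X\supseteq F\text{ convex}\}.$$
The function $d$ is monotone, and it is submodular by Lemma 3.2.

## 4. The collapse

A **code** is a pair $\gamma=(F,P)$ of disjoint sets, with $P\neq\emptyset$, such that:

- $F\le FP\in\mathcal K$ and $\delta(P/F)=0$;
- $\delta(Q/F)>0$ whenever $\emptyset\ne Q\subsetneq P$ and $FQ$ is convex;
- $F=\operatorname{hull}(\operatorname{supp}(P/F))$.

A **$\gamma$-flower** in $M$ is a *convex* copy $U=FP_1\dots P_r$ of the free amalgam of $r$ copies of $FP$ over $F$. We call $F$ its centre and the $P_i$ its petals. By Lemma 3.1, the centre together with any collection of petals is convex.

**Lemma 4.1.** *Let $Y\le M\in\overline{\mathcal K}$. Let $(F,P)$ be a code with $FP$ convex in $M$, $F\subseteq Y$ and $P\not\subseteq Y$. Then $P\cap Y=\emptyset$ and $YP=Y\otimes_FFP\le M$.*

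*Proof.* We have $\delta(FP/FP\cap Y)=-\delta(P\cap Y/F)\le0$, with equality only if $P\cap Y=\emptyset$. Apply (S2). ∎

**Lemma 4.2.** *For each code $\gamma=(F,P)$ there is an integer $\nu(\gamma)\ge\delta(F)$ with the following property. If $Y\le M\in\overline{\mathcal K}$ does not contain the centre of a $\gamma$-flower, then $Y$ meets at most $\nu(\gamma)$ of its petals.*

*Proof.* Work inside the flower $U$. Put $S=Y\cap U\le U$ and $Z=\operatorname{hull}(SF)$. By Lemma 3.2,
$$0\le\delta(Z/S)\le\delta(F)-|Z\setminus SF|-e(F\setminus S,\,S\setminus F).\tag{2}$$
Also $\delta(S)\le\delta(U)=\delta(F)$. Hence
$$\sum_i\delta(Z\cap P_i/F)=\delta(Z/F)\le\delta(F).$$
So at most $\delta(F)$ petals meet $Z$ without being contained in it. By (2), at most $\delta(F)$ petals meet $Z\setminus SF$. Thus at most $2\delta(F)$ petals meet $S$ without being contained in it.

Now consider the petals contained in $S$. By (2), at most $\delta(F)$ of them have an edge to $F\setminus S$. For $x\in F$ of sort $n\ge1$, the support of $\pi_Sx$ has size at most $1/\theta_n$, since $S$ is convex. It therefore suffices to rule out a petal $P_i\subseteq S$ that has no edge to $F\setminus S$ and meets none of these supports.

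Let $y\in P_i$ lie in a Gram sort, and put $u=\pi_Fy=\pi_{U\setminus P_i}y$. For $x\in F$ in that sort, $x-\pi_Sx$ lies in $V_{U\setminus P_i}$ and is orthogonal to $y$. So it is orthogonal to $u$, and
$$\langle u-\pi_Su,x\rangle=\langle u,x-\pi_Sx\rangle=0.$$
The vector $u-\pi_Su\in V_{SF}$ is thus orthogonal to $SF$, so it is zero.

It follows that $\operatorname{supp}(P_i/F)$ lies in the convex set $F\cap S$. By the last clause in the definition of a code, $F\subseteq S$. This is a contradiction. ∎

Enumerate the codes up to isomorphism as $\gamma_1,\gamma_2,\dots$, and put
$$\mu(\gamma_i)=2\nu(\gamma_i)+i.$$
A $\gamma$-flower with $\mu(\gamma)+1$ petals is **forbidden**. Let $\mathcal K_\mu$ consist of the members of $\mathcal K$ with no forbidden flower. It is closed under convex subsets.

**Lemma 4.3.** *Let $A\le B\in\mathcal K$, with $A$ convex in $M\in\mathcal K_\mu$. Suppose $M\otimes_AB$ contains a forbidden $\gamma_i$-flower with centre $F$.*

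(a) *If $F\subseteq M$, then $F\subseteq A$, and some petal $P\subseteq B\setminus A$ satisfies $\delta(P/A)=0$ and $AP\le B$.*

(b) *If $F\not\subseteq M$, then $i<|B\setminus A|$.*

*Proof.* (a) Some petal $P$ is not contained in $M$. By Lemma 4.1, $P\subseteq B\setminus A$ and $\operatorname{supp}(P/F)=\operatorname{supp}(P/M)\subseteq A$. Since $A$ is convex, $F\subseteq A$. Also $MP$ is strong and $\delta(P/M)=0$, so the rest follows from Lemma 3.1.

(b) By Lemma 4.2, $\mu(\gamma_i)+1\le\nu(\gamma_i)+|B\setminus A|$. ∎

A proper strong extension $A\le B$ is **minimal** if no strong subset of $B$ lies strictly between $A$ and $B$.

**Lemma 4.4.** *Let $M,B\in\mathcal K_\mu$, with $A\le M$ and $A\le B$ minimal. Then either $M\otimes_AB\in\mathcal K_\mu$, or $\delta(B/A)=0$ and $B$ embeds strongly in $M$ over $A$.*

*Proof.* Suppose the amalgam contains a forbidden flower with centre $F$. Both $M$ and $B$ are strong, and every petal meets one of them. Since $\mu>2\nu$, Lemma 4.2 puts $F$ inside $M$ or inside $B$. Lemma 4.3(a), applied symmetrically, gives $F\subseteq A$.

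By that lemma and minimality, $B\setminus A$ is a petal $P$ and $\delta(B/A)=0$. Since $B\in\mathcal K_\mu$, another petal $P'$ is not contained in $B$. It is disjoint from $P$, so it lies in $M$. Lemma 4.1 with $Y=A$ gives $B=A\otimes_FFP$ and $AP'=A\otimes_FFP'\le M$. These two structures are isomorphic over $A$. ∎

Thus $(\mathcal K_\mu,\le)$ has amalgamation. Let $M_\mu\in\overline{\mathcal K}$ be its countable Fraïssé–Hrushovski limit. It is **rich**: its convex subsets lie in $\mathcal K_\mu$, and whenever $A\le M_\mu$ and $A\le B\in\mathcal K_\mu$, there is a strong embedding of $B$ over $A$.

**Proposition 4.5.** *Every $\omega$-saturated model $M^*$ of $\operatorname{Th}(M_\mu)$ is a rich member of $\overline{\mathcal K}$.*

*Proof.* Membership in $\overline{\mathcal K}$ and the absence of forbidden flowers are elementary. It remains to embed a minimal extension $B\in\mathcal K_\mu$ of a set $A\le M^*$. By Lemma 4.4 we may assume that $Y\otimes_AB\in\mathcal K_\mu$ for every strong $Y\supseteq A$.

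Let $\Gamma$ be the finite set of codes $\gamma_i$ that embed in $B$ or have $i<|B|$. Consider the following condition $\varphi$ on a tuple $A'$ in a structure $M$:

> $A'$ is a convex copy of $A$, and $M\otimes_{A'}B$ contains no forbidden flower with code in $\Gamma$.

This condition is first-order. Indeed, the amalgam adds finitely many elements, whose relations to any $x\in M$ are determined by the quantifier-free type of $x$ over $A'$. By our assumption, $M^*\models\varphi(A)$.

Call a convex set $X$ **$r$-strong** if $\delta(X')\ge\delta(X)$ for all convex $X'\supseteq X$ of size at most $r$ that use only sorts of index at most $r$. This too is first-order. We claim that in $M_\mu$, every $r$-strong $A'$ satisfying $\varphi$ extends to an $r$-strong copy of $B$.

Put $Y=\operatorname{cl}(A')$. The set $Y\otimes_{A'}B$ is convex in $M_\mu\otimes_{A'}B$. By $\varphi$ and Lemma 4.3, it lies in $\mathcal K_\mu$. By richness we may assume $Y\otimes_{A'}B\le M_\mu$. Then $B$ is convex, because $A'$ is convex in $Y$. For convex $X\supseteq B$ as in the definition of $r$-strongness, (S1) and Lemma 3.1 give
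$$\delta(X)\ge\delta(X\cap YB)=\delta(B)+\delta(X\cap Y/A')\ge\delta(B).$$
This proves the claim. The claim transfers to $M^*$ for every $r$, and saturation gives a strong copy of $B$ over $A$. ∎

Work from now on in a monster model $\mathbb M$ of $\operatorname{Th}(M_\mu)$, and put $D=\mathbb M_0$. By richness and back-and-forth, isomorphisms between finite strong sets are elementary.

**Proposition 4.6.** *The sort $D$ is strongly minimal. Every element of $\mathbb M$ is interalgebraic with a finite tuple from $D$. For finite $A$, we have $x\in\operatorname{acl}(A)$ if and only if $d(x/A)=0$.*

*Proof.* The set $\operatorname{cl}(A)$ is finite and invariant over $A$, so it is algebraic over $A$. We may therefore assume $A$ is strong.

*Step 1: $d(x/A)=0$ implies $x\in\operatorname{acl}(A)$.* The set $\operatorname{cl}(Ax)$ is reached from $A$ by minimal extensions of predimension zero. It suffices to treat one such extension $A\le AP\le\mathbb M$. Put $F=\operatorname{hull}(\operatorname{supp}(P/A))$. By Lemma 3.1, $(F,P)$ is a code and $FP$ is convex.

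Suppose $P$ has infinitely many conjugates over $A$. Choose conjugates $P_j\not\subseteq AP_1\dots P_{j-1}$ successively. By Lemma 4.1, each union is strong, and each $P_j$ is attached freely over $F$. Since $F$ is convex in $A$, the set $FP_1\dots P_r$ is a flower for every $r$. This is impossible.

*Step 2: $D$ is strongly minimal.* Let $x\in D$ with $d(x/A)>0$. Since $Ax$ is convex and $\delta(x/A)\le1$, the set $Ax$ is strong and $x$ has no edge to $A$. So all such $x$ have the same type over $A$. There are infinitely many of them, since Lemma 4.4 allows an isolated element of sort $0$ to be added to any strong set. Hence $D$ is strongly minimal, and the last assertion holds for $x\in D$.

*Step 3: the other sorts.* Let $x\notin D$. Each neighbour $y$ of $x$ has $d(y/x)=0$. We claim that $x$ has more than $\delta(x)$ neighbours.

Otherwise take a finite strong $Y$ containing $x$ and all its neighbours. Let $B=\{x,y\}$ be a single edge with $y$ new. By richness, $Y\otimes_{\{x\}}B\notin\mathcal K_\mu$. By Lemma 4.3, a forbidden flower in it has centre $\{x\}$ and has $\{y\}$ as a petal. Its other petals give $\mu(\gamma)>\delta(x)$ neighbours of $x$, where $\gamma$ is its code. This contradiction proves the claim.

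Let $\bar y$ consist of $\delta(x)+1$ neighbours. Lemma 3.2, applied to $\{x\}$ and $\operatorname{cl}(\bar y)$, forces $x\in\operatorname{cl}(\bar y)$. Thus $d(x/\bar y)=d(\bar y/x)=0$. The remaining assertions now follow from Steps 1 and 2. ∎

Define **$T_m$** to be the theory of $D$ with all its $\emptyset$-definable relations from $\mathbb M$. It is strongly minimal.

By Proposition 4.6, the map $X\mapsto X\cap D$ is an isomorphism between the lattices of algebraically closed subsets of $\mathbb M$ and of $D$. For finite $F$ and arbitrary $E$, put
$$d(F/E)=\min\{d(F/E_0):E_0\subseteq E\text{ finite}\}.$$
This is the dimension of $\operatorname{acl}(EF)\cap D$ over $\operatorname{acl}(E)\cap D$. Write $X\downarrow_EY$ if $d(F/EY)=d(F/E)$ for all finite $F\subseteq X$. Under the lattice isomorphism, this is forking independence in $T_m$.

## 5. The geometry

Call an arbitrary set $E\subseteq\mathbb M$ **strong** if it contains $\operatorname{cl}(F)$ for each finite $F\subseteq E$. Algebraically closed sets are strong, and so are intersections of strong sets.

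Orthogonal projections onto strong sets exist. To see this, let $x\notin E$ lie in a Gram sort. By Lemma 2.1, the discrete quantity $\beta(x/Y)$ is bounded as $Y$ ranges over finite strong subsets of $E$. Choose $Y$ minimising it. Lemma 2.3 shows that $\pi_{Y'}x=\pi_Yx$ for every larger such $Y'$, and this vector is $\pi_Ex$. So the definition of freeness makes sense over any strong set.

**Lemma 5.1.** *Let $X,Y$ be strong and $E=X\cap Y$. Then $X\downarrow_EY$ if and only if $XY$ is strong and free over $E$.*

*Proof.* Suppose $X\downarrow_EY$, and let $F\subseteq X$ and $G\subseteq Y$ be finite. For all sufficiently large finite $E_0\subseteq E$, we have $d(FG/E_0)=d(F/E_0)+d(G/E_0)$. Put $X_0=\operatorname{cl}(FE_0)$ and $Y_0=\operatorname{cl}(GE_0)$. Then
$$d(X_0Y_0)\ge\delta(X_0)+\delta(Y_0)-\delta(X_0\cap Y_0)\ge\delta(\operatorname{hull}(X_0Y_0))\ge d(X_0Y_0).$$
By Lemma 3.2, $X_0Y_0$ is strong and free over $X_0\cap Y_0$. We may take $E_0$ to contain the supports of the projections of $FG$ onto $E$. It follows that $XY$ is strong and free over $E$.

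Conversely, suppose $XY$ is strong and free over $E$. Given a finite $F\subseteq X$, choose a finite $Y_0\subseteq Y$ with $d(F/Y_0)=d(F/Y)$. Put $W=\operatorname{cl}(FY_0)\subseteq XY$ and $P=W\setminus Y$. Then $\delta(P/W\cap Y)\le d(F/Y)$.

Take a finite strong $Y_1\subseteq Y$ containing $W\cap Y$ and the supports of the projections of $P$ onto $E$. We have
$$\delta(\operatorname{hull}(WY_1)/Y_1)\ge d(F/Y)\ge\delta(P/W\cap Y).$$
So $WY_1$ is free over $W\cap Y$, by Lemma 3.2. Thus $\pi_{W\cap Y}x=\pi_{Y_1}x=\pi_Ex$ for $x\in P\setminus D$. As $P$ has no edges to $Y\setminus E$, we get $\operatorname{supp}(P/W\cap Y)\subseteq W\cap E$. Therefore
$$d(F/E)\le\delta(W\cap X/W\cap E)=\delta(P/W\cap Y)\le d(F/Y).\qquad∎$$

**Proposition 5.2.** *$T_m$ interprets no infinite group.*

*Proof.* We adapt the flatness argument of [H]. Suppose an infinite group is interpretable over a small model, and let $E$ be the algebraic closure of that model in $\mathbb M$. Take independent generics $g_{01},g_{12},g_{23}$ and put
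$$g_{02}=g_{01}g_{12},\qquad g_{13}=g_{12}g_{23},\qquad g_{03}=g_{01}g_{12}g_{23}.$$
View these as labels on the edges of a tetrahedron. The labels of any spanning tree are independent generics.

By Lascar–Pillay, each $g_{ij}$ is interalgebraic over the model with a real tuple. Let $X_{ij}\subseteq\mathbb M$ be the algebraic closure of $E$ and that tuple, and let $X_{ijk}=\operatorname{acl}(X_{ij}X_{jk})$. Any two faces are independent over their common edge, so they intersect in that edge.

By Lemma 5.1, $X_{012}X_{013}$ is strong. It meets $X_{023}$ in $X_{02}X_{03}$, over which $X_{023}$ is algebraic. By Lemma 5.1 again, the union of these three faces is strong. Intersecting it with $X_{123}$ shows that $X_{12}X_{13}X_{23}$ is strong.

These three edges are pairwise independent over $E$, so they are pairwise free over $E$, and $X_{12}X_{13}$ is strong. Freeness is a condition on pairs of elements, so $X_{23}$ is free from $X_{12}X_{13}$ over $E$. Lemma 5.1 gives $X_{23}\downarrow_EX_{12}X_{13}$. This contradicts $g_{23}=g_{12}^{-1}g_{13}$. ∎

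**Proposition 5.3.** *$T_m$ is $n$-ample for $1\le n\le m$.*

*Proof.* Let $W=\{a_0,\dots,a_n\}$ have sort $n$, with
$$\langle a_i,a_j\rangle=t^{|i-j|}.$$
Add a countably infinite set $I$ of isolated elements of sort $0$. By (C4), every finite subset of $WI$ is convex, and $\delta$ is strictly increasing on these subsets. So they are all strong, contain no code, and belong to $\mathcal K_\mu$. By richness, assume that $WI$ is strong in $\mathbb M$. Then $d=\delta$ on its finite subsets. We work over $I$.

We have $\pi_{\{a_0,\dots,a_i\}}a_{i+1}=ta_i$. Hence $\delta(a_{i+1}/a_0\dots a_i)=\delta(a_{i+1}/a_i)$, which gives (A2).

Next, $\beta_k(\{a_0,a_n\})$ is $0$ for $k<n$ and $-1$ for $k=n$. So $\delta(a_0a_n)<\delta(a_0)+\delta(a_n)$, which gives (A3).

For (A1), we show that finite $X,Y\subseteq WI$ satisfy
$$\operatorname{acl}(X)\cap\operatorname{acl}(Y)=\operatorname{acl}(X\cap Y).\tag{3}$$
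Let $x$ lie in the left side. Put $X'=\operatorname{cl}(Xx)$, $Y'=\operatorname{cl}(Yx)$ and $Z=XY$. Since $\delta(X')=\delta(X)$ and $d$ is strictly increasing on subsets of $Z$, we have $X'\cap Z=X$. By (S2), $X'Z$ is strong, is free over $X$, and has predimension $\delta(Z)$. The same holds for $Y'Z$ over $Y$.

Put $P=(X'\cap Y')\setminus Z$. Then $PZ=X'Z\cap Y'Z$ is strong, so $\delta(P/Z)=0$. Freeness gives $\operatorname{supp}(P/Z)\subseteq X\cap Y$, hence $\delta(P/X\cap Y)=0$. The strong set $X'\cap Y'=P\cup(X\cap Y)$ is therefore algebraic over $X\cap Y$. It contains $x$, which proves (3).

Replace each $a_i$ by an interalgebraic tuple from $D$. Since $I$ is infinite, Lascar–Pillay turns (3) into (A1) in $T_m^{eq}$. ∎

**Proposition 5.4.** *$T_m$ is not $n$-ample for $n>m$.*

*Proof.* Suppose $a_0,\dots,a_n$ satisfy (A1) and (A2) over some parameters. We may assume the parameters are real, by passing to a model independent from the tuples [BMZ, §2]. Let $E$ be their algebraic closure in $\mathbb M$. Put
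$$A_i=\operatorname{acl}(Ea_i),\qquad B_i=\operatorname{acl}(Ea_0\dots a_i).$$
We show that $A_0\downarrow_EA_n$, so that (A3) fails.

By (A2) and transitivity, $A_j\downarrow_{A_i}B_i$ for $j\ge i$. We first derive
$$A_i\cap A_{i+1}=E,\qquad A_0\cap A_{n-1}=E,\qquad B_{n-1}\cap\operatorname{acl}(A_0A_n)=A_0.\tag{4}$$
The first equality is (A1) when $i=0$. For $i>0$ it follows inductively from $A_i\cap A_{i+1}\subseteq A_i\cap B_{i-1}\subseteq A_{i-1}\cap A_i$. The second follows from $A_{n-1}\downarrow_{A_1}A_0$, as $n\ge2$. For the third, $A_n\downarrow_{A_{i+1}}B_{i+1}$ gives
$$B_i\cap\operatorname{acl}(B_{i-1}A_n)\subseteq B_i\cap\operatorname{acl}(B_{i-1}A_{i+1})=B_{i-1}.$$
Apply this for $i=n-1,\dots,1$.

Put $H=\operatorname{acl}(A_{n-1}A_n)$ and $Y=H\cap\operatorname{acl}(A_0A_n)\supseteq A_n$. By Lemma 5.1, $HB_{n-1}$ is strong and free over $A_{n-1}$. Intersecting with $\operatorname{acl}(A_0A_n)$ shows that $YA_0$ is strong. By (4), $Y\cap A_{n-1}=Y\cap A_0=E$. In particular, there are no edges between $A_0\setminus E$ and $Y\setminus E$.

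We need one observation. Suppose $X,X'$ are strong with $X\cap X'=E$, and $v\in t^jV_X$ is orthogonal to $E$. Then $v_j$ vanishes on $E$, so it is supported outside $X'$. Hence $\pi_{X'}v\in t^{j+1}V_{X'}$, and this vector is again orthogonal to $E$.

Let $x\in A_0\setminus E$ have sort $k\ge1$, and put $v=x-\pi_Ex$. By (A2) and Lemma 5.1,
$$\pi_Yv=\pi_Y\pi_{A_{n-1}}\cdots\pi_{A_1}v.$$
Applying the observation $n$ times gives $\pi_Yv\in t^nV_Y$. This module is zero, since $n>m\ge k$. So $YA_0$ is free over $E$, and Lemma 5.1 gives $A_0\downarrow_EY$. ∎

This proves parts (1) and (2) of Theorem A.

## 6. Failure of equationality

We use the following criterion, which goes back to Hrushovski and Srour [HS]; see [MZ, §2]. For complete types $p(x;y)$ and $q(x;y)$, write $p\to q$ if some sequence $(a_i,b_i)_{i<\omega}$ has $(a_i,b_j)\models p$ for all $i<j$ and $(a_i,b_i)\models q$ for all $i$. In that case every equation in $p$ belongs to $q$. Hence a theory with distinct types $p\to q\to p$ is not equational.

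**Proof of Theorem A(3).** Every strongly minimal theory is 1-equational. Indeed, given $\varphi(x;y)$ with $x$ a single variable, let $\chi(y)$ say that $\varphi(x;y)$ has finitely many solutions. Then $\varphi$ is a Boolean combination of the equations $\chi$, $\varphi\wedge\chi$ and $\neg\varphi\wedge\neg\chi$.

Now let $m\ge2$. By (C4) and richness there is a set $\{\ell,a,b\}$ in sort 2, all of whose subsets are strong, with
$$\langle\ell,a\rangle=\langle\ell,b\rangle=t,\qquad\langle a,b\rangle=0.$$
By Lemma 5.1, $a$ and $b$ are independent. Choose algebraically independent tuples $\bar a$ and $\bar b$ from $D$ that are interalgebraic with $a$ and $b$ respectively. Then $p=\operatorname{tp}(\bar a;\bar b)$ is the generic type of a power of $D$.

Take conjugates $(a_i,b_i,\bar a_i,\bar b_i)$ over $\ell$ that are independent over $\ell$. For $i\ne j$, Lemma 5.1 shows that $\{\ell,a_i\}$ and $\{\ell,b_j\}$ are free over $\ell$. Hence
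$$\langle a_i,b_j\rangle=t^2\ne0.$$
By Ramsey's theorem and compactness we may make the sequence indiscernible, keeping this equality and the type of each term.

By Lemma 5.1, $a_0$ and $b_1$ are dependent. So $q=\operatorname{tp}(\bar a_0;\bar b_1)$ differs from $p$, and the sequence witnesses $q\to p$. Each half of a realisation of $q$ is a generic tuple, so an independent sequence of realisations of $q$ witnesses $p\to q$. ∎

**Proof of Theorem B.** All infinite free Steiner triple systems have the same theory [BC, §7]. We work in the free Steiner quasigroup on $e_1,e_2$ and $v_i,s_i$ for $i<\omega$. Put
$$w_i=e_1v_i,\qquad w'_i=e_2v_i,\qquad u_i=v_is_i,$$
$$a_i=(s_iw_i,\ u_iw'_i),\qquad b_i=w_iw'_i.$$

If $w$ is generated by the basis elements other than $x$, then replacing $x$ by $xw$ gives another basis, because $(xw)w=x$. Such moves transform
$$(e_1,e_2,v_i,s_i)\ \longmapsto\ (w_i,w'_i,u_i,s_i)\ \longmapsto\ (w_i,\ b_i,\ u_iw'_i,\ s_iw_i).$$
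So each $(a_i,b_i)$ realises the type $p$ of three distinct basis elements. Permuting the basis shows that all $(a_i,b_j)$ with $i\ne j$ have one type $q$. Thus $q\to p$.

Next, realise $q$ on each of infinitely many disjoint parts of the basis. Each half of each realisation belongs to a basis of its own free factor. So halves taken from different factors together realise $p$. Thus $p\to q$.

It remains to show $p\ne q$. Consider the three entries of $(a_0,b_1)$ together with the ten points
$$e_1,\ e_2,\ v_0,\ s_0,\ u_0,\ w_0,\ w'_0,\ v_1,\ w_1,\ w'_1.$$
These thirteen points are distinct. By their definitions, each of the ten listed points lies in at least two blocks within this set. The existence of such ten points is expressed by a formula in $q$.

Three basis elements form an initial segment of an HF-ordering in the sense of [BC, §3], in which each point lies in at most one block with two smaller points. If they satisfied this formula, the largest of the ten additional points would lie in two such blocks. So the formula is not in $p$. ∎
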